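\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjA}{Conjecture A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{queB}{Question B}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}

\title[Unirationality and the Hilbert property for quintics]{Unirationality and the Hilbert property for smooth quintic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth quintic hypersurface containing a $3$-plane, over a field of characteristic zero, is unirational over that field. It follows that every smooth complex quintic in at least $18$ variables is unirational, and that over a number field every smooth quintic in at least $18$ variables has potentially dense rational points. Morin obtained this range in 1938 for general quintics, whereas the circle method over number fields needs $129$ variables. We also prove that every smooth quintic in at least $25$ variables over a number field has the Hilbert property after a finite extension.
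\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Fano variety over a number field may have no rational points, but this is expected to be an accident of the ground field which a finite extension removes.

\begin{conjA}[see \cite{HT}]
Let $X$ be a smooth Fano variety over a number field $K$. Then rational points on $X$ are \emph{potentially dense}: there is a finite extension $K'/K$ such that $X(K')$ is Zariski dense in $X$.
\end{conjA}

A finer measure of abundance is the \emph{Hilbert property} (Definition \ref{def:hp}), which says that the rational points are not accounted for by finitely many subvarieties and covers. Fano varieties are simply connected, so the following is a case of a question of Corvaja and Zannier \cite{CZ}.

\begin{queB}
Does a smooth Fano variety with potentially dense rational points have the Hilbert property over some finite extension of the ground field?
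\end{queB}

The basic test cases are the smooth hypersurfaces $X\subset\P^n$ of degree $d\le n$. Quadrics with a rational point are rational. Cubics with a rational point are unirational, and they have the Hilbert property by work of Swinnerton-Dyer \cite{SD} and Demeio \cite{Dem}. Harris and Tschinkel \cite{HT} proved Conjecture A for quartics. This paper concerns the next case, $d=5$.

Two kinds of result are available for quintics. The first is geometric, since unirationality over $\overline K$ implies potential density. Morin \cite{Mor} proved that a \emph{general} quintic in $\P^n$ is unirational for $n\ge17$, and Conte, Marchisio and Murre \cite{CMM} treated quintics which are general among those containing a $3$-plane. Unirationality is not known to be preserved by specialization, so these theorems do not cover all smooth quintics. Harris, Mazur and Pandharipande \cite{HMP} showed that \emph{every} smooth hypersurface of degree $d$ is unirational once $n$ is very large, and Beheshti and Riedl \cite{BR} showed that $n\ge 2^{d!}$ suffices.

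The second kind is analytic. By Skinner's extension \cite{Ski} of Birch's theorem \cite{Bir}, smooth quintics over number fields satisfy the Hasse principle and weak approximation for $n\ge128$. This settles Conjecture A and Question B in that range. Over $\Q$, Browning and Prendiville \cite{BP} obtain the Hasse principle for $n\ge110$. We know of no better range in which Conjecture A has been proved for all smooth quintics. We shall prove it in the whole of Morin's range.

\subsection{Results}

\begin{theorem}\label{thm:main1}
Let $k$ be a field of characteristic zero, and let $X\subset\P^n_k$ be a smooth quintic hypersurface containing a linear subspace $\Lambda\cong\P^3_k$. Then there is a dominant rational map $\P^{n-1}_k\dashrightarrow X$ of degree at most $48$.
\end{theorem}

For example, $x_1^5+\dots+x_8^5+G(z_1,\dots,z_r)=0$ is unirational over $\Q$ for every non-singular rational quintic form $G$. Since every quintic in $\P^n$ with $n\ge17$ contains a $3$-plane over the algebraic closure, we obtain the following.

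\begin{corollary}\label{cor:main1}
Let $n\ge17$. Every smooth quintic hypersurface in $\P^n$ over a field of characteristic zero is unirational over a finite extension. In particular, Conjecture A holds for all smooth quintics in $\P^n$.
\end{corollary}

A single parametrization of degree greater than one produces only a thin set of points, so Question B needs a second construction. This one uses no $3$-plane. It starts from a rational point which is \emph{ordinary}, meaning that it satisfies three explicit conditions (Definition \ref{def:ord}). On any smooth quintic the ordinary points form a dense open subset.

\begin{theorem}\label{thm:main2}
Let $K$ be a totally imaginary number field, and let $X\subset\P^n_K$ be a smooth quintic hypersurface with $n\ge24$. If $X$ has an ordinary $K$-point, then $X$ has the Hilbert property over $K$.
\end{theorem}

\begin{corollary}\label{cor:main2}
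Question B has a positive answer for all smooth quintics in $\P^n$ with $n\ge24$.
\end{corollary}

\begin{remark}
These results do not cover the full Fano range $n\ge5$. We prove nothing for quintics with $n\le16$ which contain no $3$-plane, and we leave Question B open for $n\le23$. We also do not lower Morin's bound for the general quintic.
\end{remark}

Both theorems use the last point in which a highly tangent line meets a hypersurface. The idea of basing such lines on a linear subspace is classical; see \cite{Mor,CMM}, and \cite{BR,Che} for arbitrary degree. Our contribution to Theorem \ref{thm:main1} is to show that the construction cannot degenerate when $X$ is smooth. The main step is Proposition \ref{prop:flex}: the flex lines of the members of \emph{any} base-point-free system of quartic surfaces are parametrized by an irreducible rational variety. For Theorem \ref{thm:main2} we apply the residual-point construction twice. The resulting variety has the Hilbert property, and we use chains of lines to show that its map to $X$ has geometrically irreducible generic fiber.

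\subsection{Conventions and definitions}
All fields have characteristic zero. A variety is a geometrically integral separated scheme of finite type over a field. Points and lines are defined over the algebraic closure unless we say otherwise, and ``general'' means ``in a suitable dense open subset''. We write $\P(E)$ for the space of one-dimensional subspaces of $E$, and we use the same letter for a point and for a vector representing it. A line $\ell$ has \emph{contact order at least $m$} with a hypersurface at $x\in\ell$ if the equation of the hypersurface, restricted to $\ell$, vanishes to order at least $m$ at $x$. This includes lines contained in the hypersurface.

\section{Background}

\subsection{Hilbert property}
In this subsection $K$ is a number field.

\begin{definition}\label{def:hp}
Let $X$ be a variety over $K$. A subset of $X(K)$ is \emph{thin} if it is contained in $Z(K)\cup\bigcup_{i=1}^r\pi_i(Y_i(K))$, where $Z\subsetneq X$ is closed and the $\pi_i\colon Y_i\to X$ are dominant generically finite morphisms of varieties of degree at least $2$. The variety $X$ has the \emph{Hilbert property} if $X(K)$ is not thin.
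\end{definition}

This property is birationally invariant, and $K$-rational varieties have it by Hilbert's irreducibility theorem \cite[Ch.~3]{Ser}. We use two further permanence properties.

\begin{proposition}\label{prop:hp}
Let $f\colon T\to S$ be a dominant morphism of varieties over $K$.
\begin{enumerate}[label={\em(\roman*)}]
\item {\em\cite[Thm.~1.1]{BFP}} Suppose that the set of $s\in S(K)$ for which $f^{-1}(s)$ is a variety with the Hilbert property is not thin. Then $T$ has the Hilbert property.
\item {\em\cite[Prop.~7.13]{CTS}} Suppose that $T$ has the Hilbert property and that the generic fiber of $f$ is geometrically irreducible. Then $S$ has the Hilbert property.
\end{enumerate}
\end{proposition}

The arithmetic input for Theorem \ref{thm:main2} is the following.

\begin{theorem}\label{thm:cubic}
Let $V$ be a smooth cubic hypersurface over $K$.
\begin{enumerate}[label={\em(\roman*)}]
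\item {\em(Browning--Vishe \cite{BV})} If $\dim V\ge8$, then $V(K)\ne\emptyset$.
\item {\em(Demeio \cite{Dem})} If $\dim V\ge2$ and $V(K)\neq\emptyset$, then $V$ has the Hilbert property.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:23}
Suppose that $K$ is totally imaginary. Let $Q\subset\P^r_K$ be a smooth quadric with $r\ge22$, and let $Z\subset Q$ be a smooth divisor cut out by a cubic form. Then $Z$ has the Hilbert property.
\end{corollary}

\begin{proof}
Quadratic forms of rank at least $5$ over $K$ are isotropic. The form defining $Q$ has rank at least $23$, so its Witt index is at least $10$. Hence the variety $G$ of linear spaces $\Pi\cong\P^9$ in $Q$ has a $K$-point. It is homogeneous under the special orthogonal group, because $r+1>20$. Being a projective homogeneous variety with a $K$-point, it is $K$-rational.

Put $M=\{(\Pi,z)\in G\times Z: z\in\Pi\}$. The projection $M\to Z$ is smooth. Its fibers parametrize the $9$-dimensional isotropic subspaces of a non-degenerate form of rank $r-1\ge21$, so they are geometrically irreducible. Thus $M$ is a smooth variety. The spaces $\Pi$ cover $Q$, so a general one is not contained in $Z$. By generic smoothness, a general fiber $\Pi\cap Z$ of $M\to G$ is therefore a smooth cubic hypersurface of dimension $8$. Theorem \ref{thm:cubic} and Proposition \ref{prop:hp}(i) give the Hilbert property for $M$, and Proposition \ref{prop:hp}(ii) gives it for $Z$.
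\end{proof}

The next lemma is standard; compare its use in \cite{dJS}.

\begin{lemma}\label{lem:spec}
Let $f\colon T\to X$ be a morphism of varieties over an algebraically closed field $k$, with $T$ normal. Let $L\subset T$ be a subvariety such that $f|_L$ is dominant with geometrically irreducible generic fiber. Then $f$ is dominant with geometrically irreducible generic fiber.
\end{lemma}

\begin{proof}
The local ring $\O_{T,L}$ contains $k(X)$ and is integrally closed in $k(T)$. It therefore contains the algebraic closure $A$ of $k(X)$ in $k(T)$. As $A$ is a field, it embeds over $k(X)$ in the residue field $k(L)$. Since $k(X)$ is algebraically closed in $k(L)$, we get $A=k(X)$.
\end{proof}

\subsection{Hypersurfaces and lines}\label{ss:lines}
Let $X=\{F=0\}\subset\P(E)=\P^n$ be a smooth hypersurface of degree $d\ge2$. For $x,v\in E$ write
\[
F(x+tv)=\sum_{j=0}^d f_j(x,v)\,t^j,\qquad \nabla F(x+tv)=\sum_{j=0}^{d-1}g_j\,t^j ,
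\]
where the $g_j\in E^\vee$ depend on $(x,v)$. Then $g_j$ is the differential of $f_{j+1}$ with respect to $v$, and also the differential of $f_j$ with respect to $x$. Euler's identity gives
\begin{equation}\label{eq:euler}
g_j(v)=(j+1)f_{j+1}(x,v),\qquad g_j(x)=(d-j)f_j(x,v).
\end{equation}
If $x$ and $v$ span a line $\ell$, the span of $g_0,\dots,g_j$ depends only on the pointed line $(x,\ell)$.

For $x\in X$, the form $f_2(x,-)$ induces a quadratic form $q_x$ on $\ker(g_0)/\langle x\rangle$, the \emph{second fundamental form}. Its zeros are the lines of contact order at least $3$ at $x$, which we call \emph{flex lines}.

\begin{lemma}\label{lem:corank}
Let $\varphi\colon A\to A'$ be a finite morphism of varieties with $A$ smooth. For $j\geq 1$, the locus where $\dim\ker d\varphi\ge j$ has codimension at least $j$ in $A$. In particular, if $n\geq 2$, then $q_x$ is non-degenerate for general $x\in X$, and $q_x=0$ for only finitely many $x\in X$.
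\end{lemma}

\begin{proof}
Let $A_0$ be a component of this locus, with its reduced structure. In characteristic zero the finite map $\varphi|_{A_0}$ is generically unramified. So $T_xA_0\cap\ker d\varphi_x=0$ for general $x\in A_0$, which gives the bound. For the last assertion, apply this to the Gauss map of $X$. It is finite because it is defined by a base-point-free subsystem of $|\O_X(d-1)|$, and the kernel of its differential at $x$ is the radical of $q_x$.
\end{proof}

A line $\ell\subset X$ is \emph{free} if $H^1(\ell,N_{\ell/X}(-1))=0$. By the exact sequence
\[
0\to N_{\ell/X}(-1)\to\O_\ell^{\,n-1}\to\O_\ell(d-1)\to0,
\]
this holds if and only if $g_0,\dots,g_{d-1}$ are linearly independent. The non-free lines sweep out a proper closed subset of $X$ \cite[II.3.10]{Kol}. A line on a smooth quartic threefold has normal bundle of degree $-1$ and so is not free. Hence a general point of such a threefold lies on no line.

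\section{Two residual-point constructions}

\subsection{Flex lines of quartics}
Let $\Lambda=\P^3_k$. Let $W$ be a $k$-vector space of dimension $N+1$ with a linear map
\[
W\to H^0(\Lambda,\O(4)),\qquad b\mapsto s_b,
\]
whose image has no base point. We do not assume that this map is injective. Note that $N\ge3$. Put $S_b=\{s_b=0\}$ for $b\in\P(W)$.

The incidence variety $R=\{(x,b): s_b(x)=0\}\subset\Lambda\times\P(W)$ is a projective bundle over $\Lambda$, and $\dim R=N+2$. Let $R^\circ\subset R$ be the open set where $S_b$ is a smooth surface whose second fundamental form at $x$ is non-degenerate. It is non-empty by Bertini's theorem and Lemma \ref{lem:corank}.

Let $\Phi$ be the five-dimensional variety of flags $(x,m)$, where $m\subset\Lambda$ is a line and $x\in m$. Define
\[
I=\{(x,m,b)\in\Phi\times\P(W): s_b|_m\text{ vanishes to order at least $3$ at }x\},
\]
and let $I^\circ\subset I$ be the preimage of $R^\circ$. Then $I^\circ\to R^\circ$ is finite \'etale of degree $2$.

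\begin{proposition}\label{prop:flex}
The scheme $I^\circ$ is geometrically irreducible and $k$-rational.
\end{proposition}

The fiber of $I$ over $(x,m)\in\Phi$ is a linear space of dimension $N-\rho(x,m)$, where $\rho(x,m)\le3$ is the rank of the map sending $b$ to the $2$-jet of $s_b|_m$ at $x$. The difficulty is that a component of $I^\circ$ might lie over the closed set
\[
\Delta=\{(x,m)\in\Phi:\rho(x,m)\le2\}.
\]
We exclude this with two lemmas, in which we work over $\overline k$.

Let $\varphi\colon\Lambda\to\P(W^\vee)$ be the finite morphism defined by $W$, and put
\[
\Theta=\{(x,m)\in\Phi: d\varphi_x(T_xm)=0\}.
\]
The map sending $b$ to the $1$-jet of $s_b|_m$ at $x$ has rank $1$ on $\Theta$ and rank $2$ elsewhere.

\begin{lemma}\label{lem:theta}
We have $\dim\Theta\le2$. Moreover, the lines $m$ such that $(x,m)\in\Delta$ for all $x\in m$ form a family of dimension at most $2$. In particular, $\Delta\ne\Phi$.
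\end{lemma}

\begin{proof}
By Lemma \ref{lem:corank}, the points where $\dim\ker d\varphi=j\geq1$ form a set of dimension at most $3-j$. The fiber of $\Theta$ over each of them is $\P^{j-1}$. Hence $\dim\Theta\le2$.

Let $m$ be a line as in the statement. The Wronskian of any three of the sections $s_b|_m$ vanishes identically, so these sections span a space of dimension at most $2$. They have no common zero, so $\varphi|_m$ is a map of degree $4$ onto a line. Such a map is ramified at some point $x$, and then $(x,m)\in\Theta$. Thus $m$ lies in the image of $\Theta$ in the Grassmannian of lines.
\end{proof}

\begin{lemma}\label{lem:nodiv}
The set $\Delta$ contains no prime divisor of $\Phi$ which dominates $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $D\subset\Delta$ is such a divisor. Let $H$ and $\sigma$ be the pullbacks to $\Phi$ of the hyperplane class of $\Lambda$ and of the Pl\"ucker class of the Grassmannian, and write $D\sim\alpha H+\beta\sigma$.

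The integer $\beta$ is the degree of $D$ on a fiber $\P^2$ of $\Phi\to\Lambda$, so $\beta\ge1$. The integer $\alpha$ is the degree of $D$ on a fiber $\P^1$ of the projection to the Grassmannian. If $D$ did not dominate the Grassmannian, it would be the preimage of a three-dimensional family of lines, contrary to Lemma \ref{lem:theta}. So $\alpha\ge1$.

Take $b$ general and put $S=S_b$, a smooth quartic surface. Let $P=\P(T_S)\subset\Phi$ be the threefold of flags tangent to $S$. Let $I_b\subset P$ be the divisor of zeros of the second fundamental form. We claim that $D|_P$ is a divisor and that
\begin{equation}\label{eq:eff}
I_b-D|_P\ \text{ is effective.}
\end{equation}

Let $J\subset\Phi\times\P(W)$ be the scheme of triples for which $s_b|_m$ vanishes to order at least $2$ at $x$, so that $P$ is the fiber of $J$ over $b$. The part of $J$ over $\Theta$ has dimension at most $2+(N-1)$. Hence $\dim(P\cap\Theta)\le1$. The part of $J$ over $D\setminus\Theta$ is a $\P^{N-2}$-bundle, so it is integral of dimension $N+2$. Its general fiber over $\P(W)$ is the scheme $(D\cap P)\setminus\Theta$, which is therefore empty or reduced of dimension $2$. It follows that $P\not\subset D$, that every component of the divisor $D|_P$ has multiplicity one, and that no such component lies in $\Theta$.

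At a point of $D\setminus\Theta$ the $1$-jet map and the $2$-jet map both have rank $2$, so they have the same kernel. In other words, if $m$ is tangent to $S$ at $x$, then it is a flex line. Thus every component of $D|_P$ is a component of $I_b$, which proves \eqref{eq:eff}.

The line bundle on $\Phi$ with fibers $T_xm$ has class $2H-\sigma$. So $\xi=(\sigma-2H)|_P$ is the class of $\O_P(1)$, whose direct image on $S$ is $\Omega^1_S$. The second fundamental form is a section of $\operatorname{Sym}^2\Omega^1_S\otimes\O_S(4)$, and hence $I_b\sim2\xi+4H$. By \eqref{eq:eff}, the class
\[
(2-\beta)\,\xi+(4-2\beta-\alpha)\,H
\]
is effective on $P$. Restriction to a general fiber of $P\to S$ shows that $\beta\le2$. If $\beta=2$, we get a non-zero section of $\O_S(-\alpha)$, which is absurd. If $\beta=1$, we get a non-zero section of $\Omega^1_S(2-\alpha)$, and hence one of $\Omega^1_S(1)$. Now consider the exact sequence
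\[
0\to\O_S(-3)\to\Omega^1_{\Lambda}(1)|_S\to\Omega^1_S(1)\to0 .
\]
We have $H^1(S,\O_S(-3))=0$. By the Euler sequence, $H^0(S,\Omega^1_\Lambda(1)|_S)$ is the space of linear forms vanishing on $S$, which is zero. So $H^0(S,\Omega^1_S(1))=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
Let $I'$ be an irreducible component of $I^\circ$ over $\overline k$. It has dimension $N+2$ and surjects onto $R^\circ$, so it dominates $\Lambda$. Since $\dim\Theta\le2$, a general point of $I'$ does not lie over $\Theta$. Hence $\rho\ge2$ at such a point, and the image of $I'$ in $\Phi$ has dimension at least $(N+2)-(N-2)=4$. By Lemmas \ref{lem:theta} and \ref{lem:nodiv}, this image is not contained in $\Delta$.

Thus every geometric component of $I^\circ$ meets the open subscheme of $I$ lying over $\Phi\setminus\Delta$. That subscheme is the projectivization of a vector bundle of rank $N-2$ on the $k$-rational variety $\Phi\setminus\Delta$. So it is geometrically irreducible and $k$-rational, and the same follows for $I^\circ$.
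\end{proof}

We next show that the flex lines of a quartic threefold based at a surface reach a general point of the threefold.

\begin{proposition}\label{prop:reach}
Let $Y\subset\P^4$ be a smooth quartic threefold over an algebraically closed field. Let $S$ be a hyperplane section of $Y$, and let $S^\circ\subset S$ be a dense open subset. For general $y\in Y$ there are a point $x\in S^\circ$ and a line $\ell\not\subset Y$ such that $\ell\cdot Y=3x+y$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:lines} for $Y$, and put
\[
\Sigma=\{(x,y)\in S\times Y: f_1(x,y)=f_2(x,y)=0\}.
\]
For fixed $y$, these equations are forms of degrees $3$ and $2$ in $x$. They have a common zero on the projective surface $S$, so $\Sigma\to Y$ is surjective.

For fixed $x$, the fiber $\Sigma_x$ is cut out by the quadratic form $f_2(x,-)$ on the tangent hyperplane section of $Y$ at $x$. The Picard group of $Y$ is generated by the hyperplane class, so this section is an integral quartic surface. Hence $\dim\Sigma_x\le2$, and $\dim\Sigma_x\le1$ unless $q_x=0$. By Lemma \ref{lem:corank}, $q_x=0$ for only finitely many $x$. So the part of $\Sigma$ over $S\setminus S^\circ$ has dimension at most $2$.

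It follows that for general $y$ there is $x\in S^\circ$ with $(x,y)\in\Sigma$. A general $y$ lies neither on $S$ nor on a line of $Y$. The line joining $x$ to $y$ then has the required properties.
\end{proof}

\subsection{Lines of contact order four on quintics}\label{ss:four}
In this subsection $X\subset\P^n_k$ is a smooth quintic with $n\ge10$. For $x\in X$, let $Z_x\subset\P^{n-1}$ be the scheme of lines with contact order at least $4$ at $x$. It is defined by $f_1=f_2=f_3=0$, so it is the intersection of the quadric $\{q_x=0\}\subset\P^{n-2}$ with a cubic.

\begin{definition}\label{def:ord}
A point $x\in X$ is \emph{ordinary} if:
\begin{enumerate}[label=(\alph*)]
\item $q_x$ is non-degenerate;
\item every line of $X$ through $x$ is free;
\item $Z_x$ is smooth of dimension $n-4$; equivalently, $g_0,g_1,g_2$ are linearly independent for every line in $Z_x$.
\end{enumerate}
We denote the set of ordinary points by $U$.
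\end{definition}

The following proof differentiates a contact condition at a general point, as in the work of Landsberg \cite{Lan}.

\begin{lemma}\label{lem:ord}
The set $U$ is open and dense in $X$.
\end{lemma}

\begin{proof}
Conditions (a) and (b) hold on dense open sets by \S\ref{ss:lines}. The pairs $(x,\ell)$ with $\ell\in Z_x$ and $g_0,g_1,g_2$ dependent form a projective algebraic set, so (c) is an open condition. Suppose that some component $\mathcal S$ of this set dominates $X$.

Take a general point $(x,\ell)$ of $\mathcal S$, with $\ell$ spanned by $x$ and $v$. The point $x$ satisfies (b), and the $g_j$ are independent for a free line, so $\ell\not\subset X$. Let $m\in\{4,5\}$ be the exact contact order of $\ell$ at $x$. By generality, all members of $\mathcal S$ have contact order at least $m$, and $\mathcal S\to X$ is smooth at $(x,\ell)$. Hence for every $a\in\ker g_0$ there is $a'\in E$ such that
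\[
F\bigl(x+\varepsilon a+t(v+\varepsilon a')\bigr)\equiv0\pmod{(\varepsilon^2,\,t^m)}.
\]
Comparing coefficients, we find
\begin{equation}\label{eq:def}
g_{j+1}(a)+g_j(a')=0\qquad(0\le j\le m-2).
\end{equation}

Suppose that $\sum_{j=0}^rc_jg_j=0$ with $c_r\ne0$ and $r\le m-2$. By \eqref{eq:def}, the form $\sum_{j=0}^rc_jg_{j+1}$ vanishes on $\ker g_0$, so it is a multiple of $g_0$. This is a relation of the same kind with $r+1$ in place of $r$. We start with such a relation for some $r\le2\le m-2$, so by induction
\[
g_{m-1}\in\langle g_0,\dots,g_{m-2}\rangle .
\]
But \eqref{eq:euler} shows that $g_j(v)=0$ for $j\le m-2$, while $g_{m-1}(v)=mf_m(x,v)\ne0$. This is a contradiction.
\end{proof}

Define
\begin{align*}
C&=\{(x,y)\in U\times X: x\ne y,\ f_1(x,y)=f_2(x,y)=f_3(x,y)=0\},\\
\Gamma&=\{(x,y)\in X\times X: x\ne y,\text{ and $x,y$ span a free line of }X\}.
\end{align*}
The second is an open subscheme of $\{f_1=f_2=f_3=f_4=0\}\subset X\times X$. We write $C_x$ and $\Gamma_x$ for the fibers of the first projections, and view them as subschemes of $X$.

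\begin{lemma}\label{lem:C}
The first projections $C\to U$ and $\Gamma\to X$ are smooth, of relative dimensions $n-4$ and $n-5$ respectively. For $x\in U(k)$, the fibers $\Gamma_x\subset C_x$ are geometrically irreducible and meet $U$, and $C_x$ is $k$-birational to $Z_x$.
\end{lemma}

\begin{proof}
We take $v=y$ in \S\ref{ss:lines}, noting that $f_5(x,y)=F(y)$. Smoothness of $\Gamma\to X$ follows from the independence of $g_0,\dots,g_4$. For $C\to U$ we need the independence of $g_0,g_1,g_2,g_4$. If the line joining $x$ and $y$ lies in $X$, this follows from (b). Otherwise $f_4(x,y)\ne0$. In that case $g_0,g_1,g_2$ are independent by (c), and by \eqref{eq:euler} they vanish at $x$ while $g_4$ does not.

Let $x\in U(k)$. By (b), the lines of $X$ through $x$ form a smooth complete intersection of dimension $n-6>0$ in $\P^{n-1}$, which is geometrically irreducible. The fiber $\Gamma_x$ is the cone over it with the vertex removed, so it is geometrically irreducible too. It meets $U$ because its closure contains $x$.

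Projection from $x$ identifies $C_x\setminus\Gamma_x$ with the open subset $\{f_4\neq0\}$ of $Z_x$. The inverse sends the line spanned by $x$ and $v$ to its residual point
\[
y=f_5(x,v)\,x-f_4(x,v)\,v .
\]
The set $C_x\setminus\Gamma_x$ is dense in $C_x$ for dimension reasons, and $Z_x$ is a smooth complete intersection of positive dimension. This proves the remaining assertions.
\end{proof}

We now apply the construction twice. For $P\in U(k)$, put
\[
T_P=\{(x,y)\in C: x\in C_P\cap U\}.
\]
By Lemma \ref{lem:C}, applied over $k$ and over $\overline k$, the projection $T_P\to C_P\cap U$ is smooth with geometrically irreducible fibers and base. So $T_P$ is a smooth variety.

\begin{proposition}\label{prop:two}
The morphism $T_P\to X$, $(x,y)\mapsto y$, is dominant with geometrically irreducible generic fiber.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. We first consider chains of two lines, as in \cite{dJS}. Let
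\[
M=\{(x,y)\in\Gamma: x\in\Gamma_P\},\qquad L=\{(x,y)\in M: x\in U\}.
\]
By Lemma \ref{lem:C}, $M$ is smooth over the smooth irreducible variety $\Gamma_P$, and its fibers over the dense open set $\Gamma_P\cap U$ are irreducible. Since smooth morphisms are open, $M$ is irreducible and $L$ is dense in it.

Take $y\in U$ outside the proper closed subset $\Gamma_P\cup\{P\}$. All lines of $X$ through $P$ or $y$ are free, and no line of $X$ joins $P$ to $y$. So the fiber of the second projection $M\to X$ over $y$ is, as a set,
\[
\{x\in\P^n: F(x)=0,\ f_j(P,x)=f_j(y,x)=0\text{ for }1\le j\le4\}.
\]
This is an intersection of $9<n$ hypersurfaces in $\P^n$, so it is non-empty and connected \cite[\S3.3]{Laz}. Thus $M\to X$ is dominant. By generic smoothness its general fiber is smooth as well as connected, and hence irreducible. The generic fiber of $L\to X$ is therefore geometrically irreducible. As $L$ is a subvariety of the smooth variety $T_P$, Lemma \ref{lem:spec} applies.
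\end{proof}

\section{Proof of main results}

\subsection{Unirationality}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Write $X=\{F=0\}\subset\P(E)$ and $\Lambda=\P(E_0)$. Put $W=E/E_0$, so that $\dim\P(W)=n-4$. For $b\in\P(W)$, represented by $u\in E$, we have
\[
F(x+tu)=t\,G_u(x,t)\qquad(x\in E_0)
\]
with $G_u$ a quartic form. Let $Y_b=\{G_u=0\}\subset\langle\Lambda,u\rangle\cong\P^4$. The $Y_b$ are the fibers of the projection $\operatorname{Bl}_\Lambda X\to\P(W)$. This blow-up is smooth, so $Y_b$ is a smooth quartic threefold for general $b$.

The intersection $S_b=Y_b\cap\Lambda$ is defined by $s_b=G_u(x,0)=(\partial_uF)|_{E_0}$, which depends linearly on the class of $u$ in $W$. A base point of these forms would be a singular point of $X$. We may therefore apply Proposition \ref{prop:flex}, which gives a $k$-rational variety $I^\circ$ of dimension $n-2$, finite \'etale of degree $2$ over $R^\circ$.

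Let $(x,m,b)\in I^\circ$. Since $S_b$ is smooth at $x$, so is $Y_b$. The flex lines of $Y_b$ at $x$ form a conic in the plane $\P(T_xY_b)$. This conic meets the line $\P(T_xS_b)$ in two distinct reduced points, namely the flex lines $m$ and $m'$ of $S_b$. So the conic is smooth at $m$, and each of its geometric components passes through $m$ or $m'$.

These conics form a family over $I^\circ$. The generic conic has the smooth $k(I^\circ)$-point $m$, so its component through $m$ is defined over $k(I^\circ)$ and isomorphic to the projective line. Let $Z$ be the closure of this component in the family. Then $Z$ is birational to $I^\circ\times\P^1$, so it is $k$-rational of dimension $n-1$. After shrinking $R^\circ$ and replacing $I^\circ$ by its preimage, we may assume that the fiber of $Z$ over every $(x,m,b)\in I^\circ$ is the component of the conic through $m$. Now $I^\circ$ contains both $(x,m,b)$ and $(x,m',b)$. Hence, for $(x,b)\in R^\circ$, \emph{every} flex line of $Y_b$ at $x$ is represented by a point of $Z$.

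On the open subset of $Z$ where the flex line $\ell$ is not contained in $Y_b$, define a $k$-morphism $r$ to $X$ by
\[
r(x,m,b,\ell)=y,\qquad\text{where }\ \ell\cdot Y_b=3x+y .
\]
For general $b$, apply Proposition \ref{prop:reach} to $Y_b$, $S_b$ and $S_b^\circ=\{x:(x,b)\in R^\circ\}$. It shows that the domain of $r$ is non-empty and that the image of $r$ contains a general point of $Y_b$. The $Y_b$ with $b$ general sweep out a dense subset of $X$, so $r$ is dominant. It is generically finite because $\dim Z=\dim X$.

Finally, a general $y\in X$ determines $b$. Its preimages under $r$ correspond to the points $x\in S_b^\circ$ at which the cubic and the quadric in the proof of Proposition \ref{prop:reach} both vanish, together with a choice of $m$. There are finitely many such $x$, so they are isolated solutions, and there are at most $4\cdot3\cdot2=24$ of them by B\'ezout's theorem. Each allows at most two choices of $m$. Hence $\deg r\le48$.
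\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main1}]
Over an algebraically closed field, every hypersurface of degree $d\ge3$ in $\P^n$ contains an $s$-plane provided that $(s+1)(n-s)\ge\binom{d+s}{s}$ \cite[Thm.~2.1]{DM}. For $d=5$ and $s=3$ this reads $4(n-3)\ge56$, that is, $n\ge17$. Such a $3$-plane is defined over a finite extension, and Theorem \ref{thm:main1} applies over that extension. A unirational variety over an infinite field has Zariski-dense rational points.
\end{proof}

\subsection{Hilbert property}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For every $x\in U(K)$, the scheme $Z_x$ is a smooth cubic section of a smooth quadric in $\P^{n-2}_K$, and $n-2\ge22$. By Corollary \ref{cor:23} it has the Hilbert property. By Lemma \ref{lem:C}, so does $C_x$.

Let $P\in U(K)$. The base of the fibration $T_P\to C_P\cap U$ is a dense open subset of $C_P$, so it has the Hilbert property. The fiber over any $K$-point $x$ is $C_x$, which has it too. By Proposition \ref{prop:hp}(i), $T_P$ has the Hilbert property. Proposition \ref{prop:two} and Proposition \ref{prop:hp}(ii) now give it for $X$.
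\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main2}]
By Lemma \ref{lem:ord}, $X$ has an ordinary point over some finite extension $K'$ of the ground field. Apply Theorem \ref{thm:main2} over $K'(\sqrt{-1})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFP} L. Bary-Soroker, A. Fehm, S. Petersen, \emph{On varieties of Hilbert type.} Ann. Inst. Fourier 64 (2014), 1893--1901.

\bibitem{BR} R. Beheshti, E. Riedl, \emph{Linear subspaces of hypersurfaces.} Duke Math. J. 170 (2021), 2263--2288.

\bibitem{Bir} B. J. Birch, \emph{Forms in many variables.} Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.

\bibitem{BP} T. D. Browning, S. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables.} J. reine angew. Math. 731 (2017), 203--234.

\bibitem{BV} T. D. Browning, P. Vishe, \emph{Cubic hypersurfaces and a version of the circle method for number fields.} Duke Math. J. 163 (2014), 1825--1883.

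\bibitem{Che} R. Cheng, \emph{Unirationality of hypersurfaces via highly tangent lines.} Preprint, 2025.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications.} J. Algebra 106 (1987), 148--205.

\bibitem{CMM} A. Conte, M. Marchisio, J. P. Murre, \emph{On the unirationality of the quintic hypersurface containing a $3$-dimensional linear space.} Atti Accad. Sci. Torino Cl. Sci. Fis. Mat. Natur. 142 (2008).

\bibitem{CZ} P. Corvaja, U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties.} Math. Z. 286 (2017), 579--602.

\bibitem{DM} O. Debarre, L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete.} Math. Ann. 312 (1998), 549--574.

\bibitem{dJS} A. J. de Jong, J. Starr, \emph{Low degree complete intersections are rationally simply connected.} Preprint, 2006.

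\bibitem{Dem} J. Demeio, \emph{Elliptic fibrations and the Hilbert property.} Int. Math. Res. Not. IMRN 2021, no. 13, 10260--10277.

\bibitem{HMP} J. Harris, B. Mazur, R. Pandharipande, \emph{Hypersurfaces of low degree.} Duke Math. J. 95 (1998), 125--160.

\bibitem{HT} J. Harris, Y. Tschinkel, \emph{Rational points on quartics.} Duke Math. J. 104 (2000), 477--500.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties.} Springer, Berlin, 1996.

\bibitem{Lan} J. M. Landsberg, \emph{Is a linear space contained in a submanifold? On the number of derivatives needed to tell.} J. reine angew. Math. 508 (1999), 53--60.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I.} Springer, Berlin, 2004.

\bibitem{Mor} U. Morin, \emph{Sull'unirazionalit\`a delle ipersuperficie algebriche del quinto ordine.} Rend. Accad. Naz. Lincei (6) 27 (1938).

\bibitem{Ser} J.-P. Serre, \emph{Topics in Galois theory,} second edition. A K Peters, Wellesley, MA, 2008.

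\bibitem{Ski} C. M. Skinner, \emph{Forms over number fields and weak approximation.} Compositio Math. 106 (1997), 11--29.

\bibitem{SD} P. Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces.} Rational points on algebraic varieties, 357--404, Progr. Math. 199, Birkh\"auser, Basel, 2001.

\end{thebibliography}
\end{document}
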